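\documentclass[reqno,10pt]{amsart}
\usepackage{a4wide,amssymb}
\usepackage[colorlinks=false]{hyperref}

\title[Line collapse for the Davey--Stewartson I equation]{Line collapse and the log-log law\\ for the Davey--Stewartson I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\td}{\tilde\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

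\begin{document}

\begin{abstract}
Numerical simulations of the Hamiltonian Davey--Stewartson I equation suggest that blowup solutions collapse to a point, with a standing wave as their profile. We show that generic blowup concentrates mass on a line and at no point. There is no restriction on the size or symmetry of the data. We also embed two copies of the one-dimensional quintic Schr\"odinger equation into the equation by an exact separation of variables. This yields point collapse at the log-log rate, with a profile that depends on the total mass, and it describes all blowup solutions of minimal mass. Finally, we prove that finite-time blowup occurs for every Hamiltonian elliptic-hyperbolic Davey--Stewartson system, however defocusing its local nonlinearity.
\end{abstract}

\maketitle

\section{Introduction}

\noindent We study the Davey--Stewartson I equation
\begin{equation}\label{ds1}
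 i u_t+\Delta u+4u\,(\partial_xI_y+\partial_yI_x)|u|^2=0,\qquad z=(x,y)\in\RR^2,
\end{equation}
where
\[
 I_xf(x,y):=\frac12\int_\RR \operatorname{sgn}(x-x')f(x',y)\,dx'
\]
and $I_y$ is defined in the same way. The equation conserves the mass $\int|u|^2$, which is also invariant under its scaling. It is the integrable member of the family of elliptic-hyperbolic Davey--Stewartson systems, which describe packets of water waves with strong surface tension \cite{DS,DR,GS}.

In these systems the mean flow solves a wave equation in $(x,y)$, so a boundary condition at infinity has to be chosen. The symmetric antiderivatives in \eqref{ds1} are the choice that makes the equation Hamiltonian \cite{AMS,BMP}. Most of the rigorous literature concerns one-sided antiderivatives. In that case there are local existence results and global results for small data \cite{LP,HH,Ha,Ch}, and the integrable equation is globally solvable by inverse scattering \cite{FSu}.

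For \eqref{ds1}, Frauendiener, Klein, Muhammad and Stoilov \cite{FKMS} numerically found a localized standing wave and finite-time blowup. Their computations indicate that the blowup is self-similar and that its profile is the standing wave. They also asked whether blowup occurs for the nonintegrable systems. We show that the suggested scenario is not the generic one, determine the generic geometry of the blowup, and answer the question affirmatively.

\subsection*{The anisotropy result}
We work in the Schwartz class $\cS$. By Proposition~\ref{prop:local}, every $u_0\in\cS(\RR^2)$ gives rise to a unique maximal solution $u\in C^1([0,T),\cS(\RR^2))$. We write $T=T(u_0)$ for its lifespan. The constant
\[
 M_*:=\int_\RR R^2=\frac{\sqrt3\,\pi}{2},\qquad R(x):=\frac{3^{1/4}}{\sqrt{\cosh 2x}},
\]
is the mass of the ground state of the quintic Schr\"odinger equation
\begin{equation}\label{nls}
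 if_t+f_{xx}+|f|^4f=0,\qquad x\in\RR.
\end{equation}

\begin{definition}[Line collapse]
A solution with $T<\infty$ \emph{collapses on a line} if the following holds, possibly after exchanging $x$ and $y$. The norm $\|u_y(t)\|_{L^2}$ is bounded on $[0,T)$, and there are $x_0\in\RR$ and $t_n\to T$ such that
\begin{equation}\label{strip}
 \liminf_{n\to\infty}\int_{|x-x_0|<\varepsilon}|u(t_n)|^2\,dx\,dy\geq M_*\qquad\text{for all }\varepsilon>0 .
\end{equation}
\end{definition}

The bound on $u_y$ implies that every disc of radius $\varepsilon$ contains mass $O(\varepsilon)$, uniformly in time. Such a solution therefore concentrates no mass at any point. For $\lambda>0$ we define the stretching
\[
 \delta_\lambda u(x,y):=\lambda^{1/2}u(x,\lambda y).
\]

\begin{theorem}[Generic line collapse]\label{thm:line}
For every $u_0\in\cS(\RR^2)$ there exist $T_1,T_2\in(0,\infty]$ such that the lifespans for \eqref{ds1} satisfy
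\begin{equation}\label{lifespan}
 T(\delta_\lambda u_0)=\min\{T_1,\lambda^{-2}T_2\}\qquad\text{for all }\lambda>0 .
\end{equation}
Whenever $T_1\neq\lambda^{-2}T_2$, the solution with data $\delta_\lambda u_0$ collapses on a line.

The data whose solutions blow up in finite time without collapsing on a line form a meagre subset of $\cS(\RR^2)$. The data whose solutions collapse on a line contain a nonempty open set.
\end{theorem}

\begin{remark}
For any given datum, at most one aspect ratio can thus lead to point collapse. Data that are invariant under $x\leftrightarrow y$ have $T_1=T_2$, so line collapse cannot be observed within this symmetry class. The behavior is in contrast to the elliptic-elliptic systems, where blowup always concentrates mass in shrinking discs \cite{Ri}.
\end{remark}

\subsection*{The rate and the profile}
Let $f,g\in\cS(\RR)$ have the same mass $M>0$. We set $\alpha:=I_x|f|^2$, $\beta:=I_y|g|^2$ and
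\begin{equation}\label{U}
 U(f,g)(x,y):=\frac{\sqrt{\sinh M}\,f(x)g(y)}{D_M(\alpha(x),\beta(y))},\qquad
 D_M(\alpha,\beta):=e^{M/2}\cosh(\alpha+\beta)-e^{-M/2}\cosh(\alpha-\beta).
\end{equation}
Since $|\alpha|,|\beta|\leq M/2$, we have $D_M\geq e^{-M/2}\sinh M$, and $U(f,g)$ is a Schwartz function.

\begin{theorem}[Separation of variables]\label{thm:sep}
Let $f$ and $g$ be maximal Schwartz solutions of \eqref{nls} with the same positive mass. Then $U(f(t),g(t))$ is a maximal solution of \eqref{ds1}. Its lifespan is the smaller of the lifespans of $f$ and $g$.
\end{theorem}

For $M\geq M_*$ we introduce the profiles
\[
 P_M(x,y):=\frac{\sqrt{\sinh M}\,R(x)R(y)}{D_M(\alpha_R(x),\alpha_R(y))},\qquad
 \alpha_R(x):=\int_0^xR^2=\tfrac{\sqrt3}{2}\arctan(\sinh 2x).
\]
The choice $f=g=e^{it}R$ gives the explicit standing wave $e^{2it}P_{M_*}$. The other profiles arise in blowup.

\begin{theorem}[Log-log blowup]\label{thm:loglog}
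Let $s>1$ be sufficiently close to $1$ and let $M=s^2M_*$. The solution of \eqref{ds1} with data $U(sR,sR)$ blows up at a finite time $T$, and
\[
 \|\nabla u(t)\|_{L^2}\simeq\|u(t)\|_{L^\infty}\simeq\Big(\frac{\log|\log(T-t)|}{T-t}\Big)^{1/2}\qquad\text{as }t\to T .
\]
There are $\ell(t)\simeq\|\nabla u(t)\|_{L^2}^{-1}$ and $\vartheta(t)\in\RR$ such that $e^{i\vartheta(t)}\ell(t)u(t,\ell(t)\,\cdot)\to P_M$ in $L^2_{\mathrm{loc}}(\RR^2)$. The mass concentrated at the origin is
\begin{equation}\label{atom}
 \lim_{\varepsilon\to0}\lim_{t\to T}\int_{[-\varepsilon,\varepsilon]^2}|u(t)|^2=\int_{\RR^2}P_M^2=\log\frac{e^M\cosh M_*-1}{e^M-\cosh M_*}<M_* .
\end{equation}
\end{theorem}

\begin{remark}
These data are invariant under $x\leftrightarrow y$ and converge to $P_{M_*}$ as $s\to1$. By Theorem~\ref{thm:general} below, every nonzero standing wave in $\cS$ has mass at least $M_*$. So even for small symmetric perturbations of the standing wave, the blowup profile need not be a standing wave. The concentrated mass varies continuously with the data.
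\end{remark}

At the smallest mass for which blowup is possible, every blowup solution is separated.

\begin{theorem}[Minimal blowup]\label{thm:minimal}
A solution of \eqref{ds1} with mass $M_*$ blows up in finite time if and only if its data are $U(f_0,g_0)$ or $U(g_0,f_0)$, where $g_0\in\cS(\RR)$ is any function of mass $M_*$ and
\[
 f_0(x)=e^{-ib(x-x_0)^2}\kappa^{1/2}R(\kappa(x-x_1)),\qquad b,\kappa>0,\quad x_0,x_1\in\RR .
\]
\end{theorem}

\subsection*{The nonintegrable systems}
The general elliptic-hyperbolic system reads
\[
 iu_t+\Delta u=c_0|u|^2u+c_1u\,\partial_1\varphi,\qquad (\partial_1^2-c^2\partial_2^2)\varphi=\partial_1|u|^2,
\]
with real coefficients and $c,c_1\neq0$. We pass to characteristic coordinates and impose the Hamiltonian boundary condition. After rescaling $t$ and $u$, and reflecting $y$ if necessary, the system becomes
\begin{equation}\label{ds}
 iu_t+Lu+uK|u|^2=0,\qquad L:=\partial_x^2+2a\partial_x\partial_y+\partial_y^2,\qquad K:=4(\partial_xI_y+\partial_yI_x)-\chi,
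\end{equation}
where $|a|<1$ and $\chi\in\RR$. Equation \eqref{ds1} is the case $a=\chi=0$. The energy is
\[
 E(u):=\cQ(u)-\frac12\int|u|^2K|u|^2,\qquad \cQ(u):=-\int\bar u\,Lu\simeq\|\nabla u\|_{L^2}^2 .
\]

\begin{theorem}[Blowup for all coefficients]\label{thm:general}
For all $|a|<1$ and $\chi\in\RR$ there exists $M_c\in(0,M_*]$ with the following properties. Every solution of \eqref{ds} with mass less than $M_c$ is global and satisfies $\|u(t)\|_{L^\infty}\lesssim(1+t)^{-1}$. For every $M>M_c$ there are data of mass $M$ and negative energy, and all solutions with negative energy blow up in finite time. If $a=0$ and $\chi\geq0$, then $M_c=M_*$.
\end{theorem}

\subsection*{Additional remarks}
Formula \eqref{U} has the shape of the rank-one solutions of Fokas and Santini \cite{FS}. These are built from two \emph{linear} Schr\"odinger equations whose potentials are prescribed boundary values. The Hamiltonian condition makes the potentials depend on the solution. The substitution that linearizes the Eckhaus equation \cite{CD} then leads to \eqref{nls}. Explicit solitons of the Hamiltonian equation were obtained by B\"acklund transformations in \cite{Pem}, and an explicit blowup solution of the Davey--Stewartson II equation is due to Ozawa \cite{Oz}.

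The log-log law for \eqref{nls} was proved by Perelman \cite{Per} and by Merle and Rapha\"el \cite{MR1,MR2}, and we use it as a black box. Theorem~\ref{thm:minimal} is the analogue of Merle's theorem \cite{Me}, and the first step of its proof follows \cite{Ba,HK}. Once the Cauchy theory is available, Theorem~\ref{thm:general} follows the scheme of Glassey \cite{Gl} and Weinstein \cite{We}. The Cauchy theory combines modified energies (see, e.g., \cite{PTV}) with a Morawetz weight of the type introduced by Planchon and Vega \cite{PV}.

We prove the log-log rate only for separated solutions and do not determine the rate for generic data. Our results make no claim about one-sided boundary conditions.

\subsection*{Outline}
In Section~\ref{sec:prelim} we split the energy of \eqref{ds1} into two commuting parts and express each through a one-dimensional marginal of $|u|^2$. The nonlinearity loses a derivative, and Section~\ref{sec:lin} gives a linearized estimate which recovers it. In Section~\ref{sec:nonlin} we construct solutions and show that they persist as long as their $H^1$-norm is bounded. Section~\ref{sec:sep} treats the separated solutions. In Section~\ref{sec:global} we run the two commuting flows with independent times and show that their joint domain is a rectangle. This proves Theorem~\ref{thm:line}, and the two remaining theorems are proved afterwards.

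\subsection*{Notation}
We write $\|\cdot\|$ for the $L^2$-norm, $H^\infty:=\bigcap_kH^k$, and
\[
 \|f\|_*:=\|f\|_{L^\infty_xL^2_y}+\|f\|_{L^\infty_yL^2_x}.
\]
To a function $u$ on $\RR^2$ we associate
\[
 \rho:=|u|^2,\qquad V:=K\rho,\qquad j=(j_1,j_2):=\Im(\bar u\nabla u),\qquad r_1(x):=\int\rho\,dy,\qquad r_2(y):=\int\rho\,dx .
\]
The symbol $\partial$ stands for $\partial_x$ or $\partial_y$, and $I$ stands for $I_x$ or $I_y$. By $A\lesssim B$ we mean $A\leq CB$, and $A\simeq B$ abbreviates $A\lesssim B\lesssim A$. Constants may always depend on $a$ and $\chi$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The mean flow operator}
The operators $I_x$ and $I_y$ are skew-symmetric and commute with derivatives and translations. Since $\partial_xI_x=1$, the operator $K$ is a linear combination of operators of the form $\partial I$. In particular, $K$ is symmetric and commutes with the dilations $z\mapsto\lambda z$.

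The one-dimensional Sobolev inequality gives $\|f\|_*^2\lesssim\|f\|\|\nabla f\|$. For fixed $y$ we have $\|f_1I_x(f_2f_3)\|_{L^2_x}\leq\prod_l\|f_l\|_{L^2_x}$, and similarly for $I_y$. Hence, for each $k\in\{1,2,3\}$,
\begin{equation}\label{tri}
 \|f_1I(f_2f_3)\|\leq\|f_k\|\prod_{l\neq k}\|f_l\|_* .
\end{equation}
The Leibniz rule and the symmetry of $K$ now yield, for each $k\in\{1,2,3,4\}$,
\begin{equation}\label{quad}
 \|f_1K(f_2f_3)\|\lesssim\prod_{l=1}^3\|f_l\|_{H^1},\qquad
 \Big|\int f_1f_2K(f_3f_4)\Big|\lesssim\|f_k\|\prod_{l\neq k}\|f_l\|_{H^1}.
\end{equation}

Let $\eta_\epsilon$ be a standard even mollifier and put $K_\epsilon\rho:=\eta_\epsilon*K\rho$. This operator is symmetric. It is an average of translates of $K$, so the mollified versions of \eqref{tri} and \eqref{quad} hold uniformly in $\epsilon$.

\subsection{The partial energies}
We define
\[
 E_1(u):=\|u_x\|^2-2\int\rho\,\partial_xI_y\rho,\qquad X_1(u):=i(u_{xx}+4u\,\partial_xI_y\rho),\qquad N_1(u):=\frac13\int r_1^3\,dx,
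\]
and obtain $E_2$, $X_2$, $N_2$ by exchanging $x$ and $y$. Then \eqref{ds1} reads $u_t=X_1(u)+X_2(u)$, and
\begin{equation}\label{Esplit}
 E=E_1+E_2+2a\Re\int u_x\bar u_y+\frac\chi2\int\rho^2 .
\end{equation}
Let $e(f):=\|f'\|^2-\frac13\|f\|_{L^6}^6$ denote the energy of \eqref{nls}.

\begin{lemma}\label{lem:square}
Let $u\in\cS(\RR^2)$ and $n:=I_y\rho$. Then
\begin{equation}\label{square}
 E_1(u)=\|u_x+2nu\|^2-N_1(u),\qquad \|2nu\|^2=N_1(u).
\end{equation}
In particular,
\begin{equation}\label{uxN}
 \|u_x\|^2\leq2E_1(u)+4N_1(u).
\end{equation}
Moreover, $\phi:=\sqrt{r_1}$ satisfies $e(\phi)\leq E_1(u)$. If equality holds and $\phi>0$, then $u_x+2nu=(\phi'/\phi)u$.
\end{lemma}

\begin{proof}
We have $n_y=\rho$ and $n(x,\pm\infty)=\pm r_1(x)/2$. Therefore
\[
 \int n\rho\,dy=0,\qquad\int n^2\rho\,dy=\frac{r_1^3}{12}.
\]
Together with $-2\int\rho n_x=4\Re\int n\bar uu_x$ this gives \eqref{square}, and \eqref{uxN} follows. The first identity also shows that
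\[
 \phi\phi'=\Re\int\bar u\,(u_x+2nu)\,dy .
\]
The remaining claims are the Cauchy--Schwarz inequality in $L^2_y$ and its case of equality.
\end{proof}

\begin{lemma}[Commuting flows]\label{lem:comm}
For $u\in\cS(\RR^2)$ and $k,l\in\{1,2\}$ we have
\[
 E_k'(u)X_l(u)=0,\qquad X_1'(u)X_2(u)=X_2'(u)X_1(u).
\]
The derivative of $r_1$ in the direction $X_2$ vanishes, and so does that of $r_2$ in the direction $X_1$.
\end{lemma}

\begin{proof}
In terms of the antisymmetric form $\omega(v,w):=2\Re\int iv\bar w$ we have $E_k'(u)w=\omega(X_k(u),w)$. It therefore suffices to prove the first identity for $k=1$ and $l=2$.

The derivative of $\rho$ in the direction $X_2$ is $-2\partial_yj_2$, which proves the claim about $r_1$. Since $\partial_x(\partial_yI_x\rho)=\rho_y$, we find
\[
 E_1'(u)X_2(u)=8\int\rho_yj_1+8\int\rho\,\partial_xj_2=8\int(\rho_yj_1-\rho_xj_2).
\]
Pointwise we have
\[
 \rho_yj_1-\rho_xj_2=2\rho\Im(\bar u_yu_x)=\rho(\partial_yj_1-\partial_xj_2).
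\]
An integration by parts shows that the integral equals its own negative, so it vanishes.

We now differentiate $\omega(X_1,X_2)=0$ in a direction $w$. The Hessian of $E_k$ is symmetric, that is, $\omega(X_k'w,v)=\omega(X_k'v,w)$. Thus $\omega(X_1'X_2-X_2'X_1,w)=0$ for all $w\in\cS$.
\end{proof}

\subsection{The quintic equation}
Equation \eqref{nls} is locally well-posed in $\cS(\RR)$ and conserves the mass and $e$. Its solutions persist as long as $\|f_x\|$ is bounded \cite{Ca}. We use the following three results.

\begin{enumerate}
\item[(Q1)] (Weinstein \cite{We}.) If $f\in H^1(\RR)$ and $\|f\|^2\leq M_*$, then $e(f)\geq0$. The nonnegative functions with $\|f\|^2=M_*$ and $e(f)=0$ are exactly $\kappa^{1/2}R(\kappa(\cdot-x_1))$ with $\kappa>0$ and $x_1\in\RR$. In particular, $e(sR)<0$ for $s>1$.

\item[(Q2)] (Hmidi and Keraani \cite{HK}.) Let $(v_n)$ be bounded in $H^1(\RR)$ with $\|v_n'\|=1$ and $\limsup e(v_n)\leq0$. Then suitable translates of a subsequence converge weakly to a function of mass at least $M_*$.

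\item[(Q3)] (Merle and Rapha\"el \cite{MR1,MR2}.) There is $\eta>0$ such that every $H^1$-solution of \eqref{nls} with $M_*<\|f\|^2<M_*+\eta$ and $e(f)<0$ blows up at a finite time $T$, with
\[
 \|f_x(t)\|\simeq\Big(\frac{\log|\log(T-t)|}{T-t}\Big)^{1/2}\qquad\text{as }t\to T.
\]
Moreover, there are $\ell(t)\simeq\|f_x(t)\|^{-1}$, real functions $x(t)$ and $\gamma(t)$, and $f^*\in L^2$ such that
\[
 f(t)-\frac{e^{i\gamma(t)}}{\ell(t)^{1/2}}R\Big(\frac{\cdot-x(t)}{\ell(t)}\Big)\to f^*\qquad\text{in }L^2\text{ as }t\to T .
\]
\end{enumerate}

\section{The linearized evolution}\label{sec:lin}

Derivatives of a solution and differences of two solutions satisfy equations of the same form, and we treat both at once. Everything in this section also holds with $K_\epsilon$ in place of $K$, uniformly in $\epsilon$.

\begin{lemma}\label{lem:lin}
Let $u,v,w\in C^1([0,T],H^\infty)$ and suppose that
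\[
 \|u\|_{H^1}+\|v\|_{H^1}\leq A_1,\qquad\|u_t\|+\|v_t\|\leq A_2 .
\]
Put $h:=\frac12(u+v)$, $W:=\frac12K(|u|^2+|v|^2)$ and $\sigma:=2\Re(\bar hw)$. If
\begin{equation}\label{lin}
 iw_t+Lw+Ww+hK\sigma=F,
\end{equation}
then, with $C_1=C_1(A_1)$ and $C_2=C_2(A_1,A_2)$,
\[
 \|w(t)\|_{H^1}\leq C_1e^{C_2t}\Big(\|w(0)\|_{H^1}+\int_0^t\|F\|_{H^1}\Big).
\]
\end{lemma}

\begin{proof}
We use the modified energy
\[
 \cE(w):=\cQ(w)-\int W|w|^2-\frac12\int\sigma K\sigma .
\]
By \eqref{quad},
\begin{equation}\label{coerc}
 |\cE(w)-\cQ(w)|\lesssim A_1^2\|w\|\|w\|_{H^1}.
\end{equation}
Let $G:=Lw+Ww+hK\sigma$, so that $w_t=i(G-F)$. The terms of $\frac{d}{dt}\cE$ which contain $w_t$ add up to $-2\Re\int\bar Gw_t$. Hence
\begin{equation}\label{Eid}
 \frac{d}{dt}\cE(w)=2\Re\int iF\bar G-\int\Re(\bar uu_t+\bar vv_t)\,K|w|^2-2\int\Re(\bar h_tw)\,K\sigma .
\end{equation}
By \eqref{quad}, the last two terms are $O(A_1A_2\|w\|_{H^1}^2)$, and $\|G\|_{H^{-1}}\lesssim(1+A_1^2)\|w\|_{H^1}$. Likewise,
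\[
 \Big|\frac{d}{dt}\|w\|^2\Big|\lesssim\big(A_1^2\|w\|_{H^1}+\|F\|\big)\|w\| .
\]
For large $C=C(A_1)$, the quantity $\mathcal N:=\cE(w)+C\|w\|^2$ is equivalent to $\|w\|_{H^1}^2$, with constants depending only on $A_1$. It satisfies
\[
 \mathcal N'\leq C(A_1,A_2)\mathcal N+C(A_1)\mathcal N^{1/2}\|F\|_{H^1},
\]
and Gronwall's inequality finishes the proof.
\end{proof}

If $u$ solves \eqref{ds}, then $w=\partial u$ solves \eqref{lin} with $v=u$ and $F=0$. For $w=u-v$ we have
\begin{equation}\label{diff}
 uK|u|^2-vK|v|^2=Ww+hK\sigma ,
\end{equation}
so differences of solutions solve \eqref{lin} as well.

\begin{corollary}\label{cor:high}
Let $u\in C^1([0,T],H^\infty)$ solve \eqref{ds} with $\|u\|_{H^2}\leq A$. For every $k\geq3$, the norm $\|u\|_{H^k}$ is bounded on $[0,T]$ in terms of $k$, $A$, $T$ and $\|u(0)\|_{H^k}$.
\end{corollary}

\begin{proof}
The equation and \eqref{quad} bound $\|u_t\|$ in terms of $A$. For $|\gamma|=k-1$, the function $w=\partial^\gamma u$ solves \eqref{lin} with $v=u$. Here $F$ is a linear combination of terms
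\[
 \partial^{\gamma_1}u\,K(\partial^{\gamma_2}u\,\partial^{\gamma_3}\bar u),\qquad\gamma_1+\gamma_2+\gamma_3=\gamma,\quad|\gamma_l|\leq k-2 .
\]
Thus $F$ and $\nabla F$ are sums of terms as in \eqref{tri}. The factors are derivatives of $u$ or $\bar u$, and we list their orders as $k_1\geq k_2\geq k_3$. Then $k_1\leq k$ and $k_1+k_2+k_3\leq k+1$.

If $k_1=k$, then $k_2,k_3\leq1$. Otherwise $k_2\leq k_1\leq k-1$ and $k_3\leq k-2$. In both cases we place the highest derivative in $L^2$ and obtain $\|F\|_{H^1}\lesssim\|u\|_{H^{k-1}}^2\|u\|_{H^k}$. The claim follows by induction from Lemma~\ref{lem:lin} and Gronwall's inequality.
\end{proof}

\section{The nonlinear equation}\label{sec:nonlin}

\subsection{Local existence}

\begin{proposition}\label{prop:local}
For $u_0\in\cS(\RR^2)$, equation \eqref{ds} has a unique maximal solution $u\in C^1([0,T),\cS)$ with $u(0)=u_0$. The mass and the energy are conserved, and $T$ is bounded from below in terms of $\|u_0\|_{H^2}$.
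\end{proposition}

\begin{proof}
The operator $K_\epsilon$ is convolution with a smooth kernel whose derivatives are all bounded. Hence $u\mapsto uK_\epsilon|u|^2$ is locally Lipschitz on $H^k$, with $\|uK_\epsilon|u|^2\|_{H^k}\leq C_{k,\epsilon}\|u\|^2\|u\|_{H^k}$. Since the mass is conserved, the mollified equation has a global solution $u^\epsilon$ in $H^\infty$.

Suppose that $\|u^\epsilon\|_{H^1}\leq\|u_0\|_{H^1}+1$ and $\|u^\epsilon\|_{H^2}\leq\Gamma$ on $[0,t]$. Then $\|u^\epsilon_t\|\leq C(\Gamma)$. Lemma~\ref{lem:lin} for $w=\partial u^\epsilon$ and interpolation give
\[
 \|u^\epsilon(t)\|_{H^2}\leq C_0e^{C(\Gamma)t}\|u_0\|_{H^2},\qquad\|u^\epsilon(t)-u_0\|_{H^1}\leq C(\Gamma)t^{1/2},
\]
where $C_0\geq1$ depends only on $\|u_0\|_{H^1}$. We choose $\Gamma=4C_0\|u_0\|_{H^2}$. By continuity, both assumptions then hold on an interval $[0,\tau]$ whose length depends only on $\|u_0\|_{H^2}$. By Corollary~\ref{cor:high}, all Sobolev norms of $u^\epsilon$ are bounded there, uniformly in $\epsilon$.

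Consequently, $u^{\epsilon'}$ solves the equation for $u^\epsilon$ up to an error $O(\epsilon+\epsilon')$ in $H^1$. By \eqref{diff} and Lemma~\ref{lem:lin}, the family $u^\epsilon$ converges in $H^1$, and by interpolation in every $H^k$. The limit solves \eqref{ds}, and the same lemma gives uniqueness.

The potential $V$ is real and bounded together with all its spatial derivatives. The linear Schr\"odinger equation with such a potential preserves $\cS$, so $u\in C^1([0,\tau],\cS)$. The conservation laws follow by differentiation.
\end{proof}

\subsection{A continuation criterion}
The exponent in Lemma~\ref{lem:lin} depends on the $H^2$-norm of the solution. We remove this dependence by means of a smoothing estimate.

\begin{proposition}\label{prop:cont}
Let $u$ solve \eqref{ds} on $[0,T)$ with $T<\infty$, and suppose that $\|u(0)\|_{H^2}\leq A$ and $\sup_t\|u(t)\|_{H^1}\leq A$. Then $\sup_t\|u(t)\|_{H^2}\leq C(A,T)$, where $C$ is nondecreasing in $T$. In particular, $u$ extends beyond $T$.
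\end{proposition}

\begin{proof}
Implicit constants may depend on $A$ and on an upper bound for $T$. Let $H(t):=2+\sup_{s\leq t}\|u(s)\|_{H^2}$. Sobolev embedding, \eqref{quad} and the Brezis--Gallou\"et inequality \cite{BG} give
\[
 \|u\|_*+\|u\|_{L^4}\lesssim1,\qquad\|\nabla u\|_*+\|\nabla u\|_{L^4}\lesssim H^{1/2},\qquad\|u_t\|\lesssim H,\qquad\|u\|_{L^\infty}\lesssim\log H .
\]
We put $\td:=\partial_y+a\partial_x$, so that $L=(1-a^2)\partial_x^2+\td^2$, and
\[
 B_2(t)^2:=\int r_2\,|\td u_y|^2 .
\]
Let $B_1$ be the same quantity with $x$ and $y$ exchanged, and let $B:=B_1+B_2$.

\medskip
\textbf{Step 1. Pointwise bounds.}
Define
\[
 \zeta_2(y):=r_2^{1/2}\|\td u_y\|_{L^2_x}+\|\nabla u\|_{L^2_x}^2,
\]
and define $\zeta_1(x)$ symmetrically. Both have $L^2(\RR)$-norm $O(B+H^{1/2})$. The Leibniz rule gives
\begin{equation}\label{zeta}
 |I_x\partial_y(\bar u\,\td u)|\lesssim\zeta_2 .
\end{equation}
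Taking real parts, we see that $Z:=I_x\td\rho_y$ satisfies $|Z|\lesssim\zeta_2$. Since $I_x\rho_{yy}=Z-a\rho_y$, we have
\begin{equation}\label{Vy}
 V_y=4Z+4\rho_x-(4a+\chi)\rho_y .
\end{equation}
The continuity equation reads $\rho_t=-2\partial_y\Im(\bar u\,\td u)-2\partial_x(j_1+aj_2)$. Thus the imaginary part of \eqref{zeta} controls $I_x\rho_t$ up to a term $O(|u||\nabla u|)$. By symmetry we arrive at
\[
 |\nabla V|+|I_x\rho_t|+|I_y\rho_t|\lesssim\Theta:=\zeta_1+\zeta_2+|u||\nabla u| .
\]
This majorant satisfies
\begin{equation}\label{Theta}
 \|\Theta\nabla u\|\lesssim(B+H^{1/2})\|\nabla u\|_*+\|u\|_{L^\infty}\|\nabla u\|_{L^4}^2\lesssim BH^{1/2}+H\log H .
\end{equation}

\medskip
\textbf{Step 2. The energy estimate.}
For $w=\partial u$, the identity \eqref{Eid} becomes
\[
 \frac{d}{dt}\cE(w)=-\int\rho_tK|w|^2-2\int\Re(\bar u_tw)\,\partial V .
\]
The first integral is a linear combination of terms $\int(I\rho_t)\,\partial|w|^2$. Both integrals are therefore $O(H\|\Theta\nabla u\|)$. With \eqref{coerc} and \eqref{Theta} we conclude that
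\begin{equation}\label{H2}
 H(t)^2\lesssim1+\int_0^t\big(BH^{3/2}+H^2\log H\big).
\end{equation}

\medskip
\textbf{Step 3. The smoothing estimate.}
Let $w=u_y$, so that $w_t=iLw+iN$ with $N:=Vw+V_yu$. We set
\[
 m(t,y):=\int_{-\infty}^yr_2,\qquad\cP:=\int m\Im(\bar w\,\td w).
\]
Then $0\leq m\lesssim1$, $\td m=r_2\lesssim1$ and $|\cP|\lesssim H$. The usual Morawetz computation yields
\[
 \cP'=2B_2^2+\frac12\int\partial_yr_2\,\td|w|^2+\int m_t\Im(\bar w\,\td w)+\int m\Re(\bar w\,\td N-\bar N\,\td w).
\]
Since $|\partial_yr_2|+|m_t|\lesssim r_2^{1/2}\|\nabla u\|_{L^2_x}$, the second and third terms are $O(BH^{1/2})$.

In the last term we integrate by parts and use $2\Re(\bar u\,\td w)=\td\rho_y-2\Re(\bar w\,\td u)$. It becomes
\[
 \int m\,\td V\,|w|^2-\int r_2V_y\Re(\bar wu)+2\int mV_y\Re(\bar w\,\td u)-\int mV_y\,\td\rho_y .
\]
The first three integrals are $O(\|\Theta\nabla u\|)$. In the fourth we insert \eqref{Vy}. We have $\td\rho_y=Z_x$, and the boundary condition gives $Z(+\infty,y)=-Z(-\infty,y)$. Hence the term of highest order vanishes:
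\[
 \int mZ\,\td\rho_y=\frac12\int m\,\big[Z^2\big]_{x=-\infty}^{x=+\infty}\,dy=0 .
\]
What remains are integrals of $m$ against the products $\rho_x\rho_{yy}$, $\rho_x\rho_{xy}$, $\rho_y\rho_{yy}$ and $\rho_y\rho_{xy}$. Each product is the divergence of a quadratic expression in $\nabla\rho$. These integrals are therefore $O(\int r_2|\nabla\rho|^2)=O(H)$.

Altogether, $\cP'\geq2B_2^2-C(BH^{1/2}+H\log H)$. We add the corresponding inequality for $B_1$, apply Young's inequality and integrate to obtain
\begin{equation}\label{smooth}
 \int_0^tB^2\lesssim H(t)\log H(t).
\end{equation}

\medskip
\textbf{Step 4. Conclusion.}
Let $\Xi(t):=2+\int_0^tH^2$. Since $H$ is nondecreasing, \eqref{smooth} implies
\[
 \int_0^tBH^{3/2}\lesssim H(t)\big(\Xi(t)\log H(t)\big)^{1/2}.
\]
Thus \eqref{H2} gives $H^2\lesssim\Xi\log H$. It follows first that $H\lesssim\Xi$, and then that $\Xi'\lesssim\Xi\log\Xi$. Hence $\Xi$ and $H$ are bounded on $[0,T)$.
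\end{proof}

\begin{corollary}[Stability]\label{cor:stab}
Given $A,T_0>0$, there are $\varepsilon_0,C>0$ with the following property. Let $v\in C^1([0,T_0],\cS)$ satisfy
\[
 iv_t+Lv+vK|v|^2=F,\qquad\|v\|_{H^1}+\|v_t\|\leq A .
\]
Let $u_0\in\cS$ satisfy $\|u_0\|_{H^2}\leq A$ and
\[
 \varepsilon:=\|u_0-v(0)\|_{H^1}+\int_0^{T_0}\|F\|_{H^1}\leq\varepsilon_0 .
\]
Then $T(u_0)>T_0$ and $\|u-v\|_{H^1}\leq C\varepsilon$ on $[0,T_0]$. In particular, the lifespan is lower semicontinuous on $\cS$.
\end{corollary}

\begin{proof}
As long as $\|u\|_{H^1}\leq A+1$, Proposition~\ref{prop:cont} bounds $\|u\|_{H^2}$, and hence $\|u_t\|$, in terms of $A$ and $T_0$. Lemma~\ref{lem:lin} and \eqref{diff} then give $\|u-v\|_{H^1}\leq C\varepsilon$. If $C\varepsilon_0\leq\frac12$, the claim follows by continuity.
\end{proof}

\subsection{Virial identities}
Let $q(z):=(x^2-2axy+y^2)/(1-a^2)$ be the quadratic form dual to $L$.

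\begin{lemma}\label{lem:virial}
Solutions of \eqref{ds} satisfy
\[
 \frac{d}{dt}\int q\rho=4\int z\cdot j,\qquad\frac{d^2}{dt^2}\int q\rho=8E .
\]
Solutions of \eqref{ds1} conserve $E_1$ and $E_2$ separately and satisfy
\[
 \frac{d}{dt}\int x^2\rho=4\int xj_1,\qquad\frac{d^2}{dt^2}\int x^2\rho=8E_1 .
\]
\end{lemma}

\begin{proof}
The conservation laws are contained in Lemma~\ref{lem:comm}, and the first derivatives come from the continuity equation. For a real potential $V$ one has
\[
 \frac{d}{dt}\int z\cdot j=2\cQ(u)+\int\rho\,z\cdot\nabla V,\qquad
 \frac{d}{dt}\int xj_1=2\|u_x\|^2+\int\rho\,xV_x,
\]
where the second formula is for $a=0$. Let $Y$ be a vector field with constant divergence $d$, and let $S$ be a symmetric operator with $[Y,S]=cS$. Then
\[
 \int\rho\,YS\rho=\frac{c-d}{2}\int\rho S\rho .
\]
For $Y=z\cdot\nabla$ and $S=K$ we have $d=2$ and $c=0$. For $Y=x\partial_x$ we have $d=1$, with $c=-1$ for $S=\partial_xI_y$ and $c=1$ for $S=\partial_yI_x$.
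\end{proof}

\section{The separated solutions}\label{sec:sep}

\subsection{Reduction to one dimension: Proof of Theorem~\ref{thm:sep}}
We write $D=D_M$ and $\Lambda:=\log D$. Directly from \eqref{U},
\begin{equation}\label{Did}
 D_{\alpha\alpha}=D,\qquad\Lambda_{\alpha\beta}=\frac{2\sinh M}{D^2},\qquad D(\alpha,\pm M/2)=e^{\pm\alpha}\sinh M .
\end{equation}
The function $D$ is symmetric, so the same identities hold with $\alpha$ and $\beta$ exchanged.

\begin{lemma}\label{lem:U}
The function $u=U(f,g)$ and $n=I_y\rho$ satisfy
\[
 \rho=\tfrac12\Lambda_{\alpha\beta}|f|^2|g|^2,\qquad r_1=|f|^2,\qquad n=\tfrac12\Lambda_\alpha|f|^2,\qquad u_x+2nu=\frac{\sqrt{\sinh M}\,f_x\,g}{D}.
\]
Moreover, $E_1(u)=e(f)$ and $\|u_x\|^2=\|f_x\|^2+\frac13\|f\|_{L^6}^6$.
\end{lemma}

\begin{proof}
The first formula is the second identity in \eqref{Did}. The third identity there shows that $\Lambda_\alpha=\pm1$ at $\beta=\pm M/2$. Since $d\beta=|g|^2dy$, integration in $y$ gives $r_1$ and $n$. The fourth formula follows by differentiating \eqref{U}.

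The substitution $d\beta=|g|^2dy$ also gives
\[
 \frac12\int\Lambda_{\alpha\beta}|g|^2\,dy=1,\qquad\int\Lambda_\alpha\Lambda_{\alpha\beta}|g|^2\,dy=0 .
\]
Hence $\|u_x+2nu\|=\|f_x\|$, and $u_x+2nu$ is orthogonal to $nu$. The last two claims now follow from \eqref{square}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
The mass $M$ is constant in time. We regard $\Lambda$ as a function of $(t,x,y)$, so that $u=\sqrt{\sinh M}\,fg\,e^{-\Lambda}$. By Lemma~\ref{lem:U}, the potential in \eqref{ds1} is $2\Lambda_{xx}+2\Lambda_{yy}$. The left-hand side of \eqref{ds1} therefore equals $\sqrt{\sinh M}\,e^{-\Lambda}(gF_1+fF_2)$, where
\[
 F_1=if_t-i\Lambda_\alpha\alpha_tf+f_{xx}-2\Lambda_\alpha|f|^2f_x+(\Lambda_x^2+\Lambda_{xx})f
\]
and $F_2$ is the corresponding expression in $g$, $\beta$ and $y$. From $D_{\alpha\alpha}=D$ and the continuity equation for $f$ we get
\[
 \Lambda_x^2+\Lambda_{xx}=\frac{D_{xx}}{D}=|f|^4+2\Lambda_\alpha\Re(\bar ff_x),\qquad\alpha_t=-2\Im(\bar ff_x).
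\]
The coefficient of $\Lambda_\alpha$ in $F_1$ is thus
\[
 2if\Im(\bar ff_x)-2|f|^2f_x+2f\Re(\bar ff_x)=0 .
\]
Hence $F_1=if_t+f_{xx}+|f|^4f=0$, and likewise $F_2=0$. The solution is maximal because $\|u_x\|\geq\|f_x\|$ and $\|u_y\|\geq\|g_y\|$.
\end{proof}

\subsection{Point collapse: Proof of Theorem~\ref{thm:loglog}}

\begin{proof}[Proof of Theorem~\ref{thm:loglog}]
Let $f$ solve \eqref{nls} with $f(0)=sR$. Then $f$ is even, (Q3) applies, and $u=U(f,f)$ by Theorem~\ref{thm:sep}.

\medskip
\textbf{Step 1. The rate.}
Since $e(f)<0$, we have
\[
 3\|f_x\|^2\leq\|f\|_{L^6}^6\leq M\|f\|_{L^\infty}^4\leq M^2\|f_x\|^2 .
\]
Lemma~\ref{lem:U} and \eqref{U} now give $\|\nabla u\|\simeq\|f_x\|\simeq\|f\|_{L^\infty}^2\simeq\|u\|_{L^\infty}$.

\medskip
\textbf{Step 2. The profile.}
As $f$ is even, the odd part of the modulated ground state in (Q3) converges strongly in $L^2$. It converges weakly to zero because $\ell(t)\to0$, so its norm tends to zero. This forces $x(t)/\ell(t)\to0$, and we may take $x(t)=0$. It follows that
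\[
 e^{-i\gamma}\ell^{1/2}f(t,\ell\,\cdot)\to R\qquad\text{in }L^2_{\mathrm{loc}}(\RR).
\]
By evenness, $\alpha(t,x)=\int_0^x|f(t)|^2$. Thus $\alpha(t,\ell\,\cdot)\to\alpha_R$ locally uniformly. Inserting both limits into \eqref{U} gives the convergence to $P_M$, with $\vartheta=-2\gamma$.

\medskip
\textbf{Step 3. The concentrated mass.}
Let $h:=\alpha(t,\varepsilon)$. By Lemma~\ref{lem:U},
\[
 \int_{[-\varepsilon,\varepsilon]^2}\rho=\frac12\int_{[-h,h]^2}\Lambda_{\alpha\beta}\,d\alpha\,d\beta=\log\frac{D(h,h)}{D(h,-h)}=\log\frac{e^M\cosh2h-1}{e^M-\cosh2h}.
\]
By (Q3), $2h\to M_*+\int_{-\varepsilon}^\varepsilon|f^*|^2$ as $t\to T$. This gives the value of the double limit in \eqref{atom}. The same computation with $h=M_*/2$ evaluates $\int P_M^2$. The resulting expression equals $M_*$ for $M=M_*$ and is strictly decreasing in $M$.
\end{proof}

\section{Evolution for arbitrary initial data}\label{sec:global}

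\subsection{The two lifespans: Proof of Theorem~\ref{thm:line}}

\begin{lemma}\label{lem:conc}
Let $u$ solve \eqref{ds1} on $[0,T)$ with $T<\infty$, and suppose that $\|u_x\|$ is unbounded. Then \eqref{strip} holds for some $x_0\in\RR$ and $t_n\to T$.
\end{lemma}

\begin{proof}
Choose $t_n\to T$ with $\|u_x(t_n)\|\to\infty$, and put $\phi_n:=r_1(t_n)^{1/2}$. By \eqref{uxN} we have $\|\phi_n\|_{L^6}\to\infty$, and hence $\kappa_n:=\|\phi_n'\|\to\infty$. Since $e(\phi_n)\leq E_1$, we can apply (Q2) to $\kappa_n^{-1/2}\phi_n(\cdot/\kappa_n)$. Along a subsequence we obtain points $x_n$ such that
\[
 \liminf_{n\to\infty}\int_{|x-x_n|<\varepsilon}\phi_n^2\,dx\geq M_*\qquad\text{for all }\varepsilon>0 .
\]
By Lemma~\ref{lem:virial}, $\int x^2\phi_n^2$ is bounded. So $(x_n)$ is bounded and has a convergent subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
We have $X_1(\delta_\lambda v)=\delta_\lambda X_1(v)$ and $X_2(\delta_\lambda v)=\lambda^2\delta_\lambda X_2(v)$. The solution of \eqref{ds1} with data $\delta_\lambda u_0$ is therefore $\delta_\lambda v^\mu$, where $\mu=\lambda^2$ and
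\begin{equation}\label{mu}
 \partial_tv^\mu=X_1(v^\mu)+\mu X_2(v^\mu),\qquad v^\mu(0)=u_0 .
\end{equation}
Let $\tau(\mu)$ be the lifespan of $v^\mu$. We collect these solutions into one function of two times by setting
\[
 \cD:=\{(t,\mu t):\mu>0,\ 0<t<\tau(\mu)\},\qquad\Psi(t,\mu t):=v^\mu(t).
\]
By Lemma~\ref{lem:comm}, $E_1(\Psi)$ and $E_2(\Psi)$ are constant on $\cD$. In view of \eqref{uxN} and Proposition~\ref{prop:cont},
\begin{equation}\label{crit}
 v^\mu\text{ can be continued as long as }N_1(v^\mu)\text{ and }N_2(v^\mu)\text{ are bounded.}
\end{equation}

\medskip
\textbf{Step 1. Each marginal depends locally on one time only.}
Fix $\mu_0>0$ and $t_0<\tau(\mu_0)$. Write $v=v^{\mu_0}$ and
\[
 \tilde v:=v+(\mu-\mu_0)\,t\,X_2(v).
\]
We insert $\tilde v$ into \eqref{mu}. The error is a polynomial in $\mu-\mu_0$ without constant term. Its linear coefficient is
\[
 X_2+tX_2'(X_1+\mu_0X_2)-t(X_1'+\mu_0X_2')X_2-X_2=t(X_2'X_1-X_1'X_2),
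\]
which vanishes by Lemma~\ref{lem:comm}. Corollary~\ref{cor:stab}, applied to $\delta_{\sqrt\mu}\,\tilde v$, shows that for $\mu$ near $\mu_0$ we have $\tau(\mu)>t_0$ and
\[
 \sup_{0\leq t\leq t_0}\|v^\mu-\tilde v\|_{H^1}=O(|\mu-\mu_0|^2).
\]
Hence $\cD$ is open, and $(t,\mu)\mapsto v^\mu(t)\in H^1$ is differentiable with $\partial_\mu v^\mu=tX_2(v^\mu)$. In the coordinates $(s_1,s_2)=(t,\mu t)$ this says that
\[
 \partial_{s_1}\Psi=X_1(\Psi),\qquad\partial_{s_2}\Psi=X_2(\Psi).
\]
By Lemma~\ref{lem:comm}, $r_1$ and $N_1$ are constant along vertical segments in $\cD$. Similarly, $r_2$ and $N_2$ are constant along horizontal segments.

\medskip
\textbf{Step 2. If $(s_1,s_2)\in\cD$, then $(0,s_1]\times(0,s_2]\subseteq\cD$.}
Let $\mu_0:=s_2/s_1$. By symmetry it suffices to treat the triangle below the diagonal, that is, to show that $\tau(\mu)>s_1$ for all $\mu\leq\mu_0$. Let $\mu_*$ be the infimum of those $\mu\in(0,\mu_0]$ for which $\tau>s_1$ on $[\mu,\mu_0]$, and suppose that $\mu_*>0$.

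Consider a point $(t,\mu_*t)\in\cD$ with $t\leq s_1$. It is joined to the ray of slope $\mu_0$ by a vertical segment and by a horizontal segment. All other points of these segments have slope in $(\mu_*,\mu_0]$ and first coordinate at most $s_1$. Both segments thus lie in $\cD$.

By Step 1, $N_1(v^{\mu_*}(t))$ and $N_2(v^{\mu_*}(t))$ are bounded by the maxima of $N_1(v^{\mu_0})$ and $N_2(v^{\mu_0})$ over $[0,s_1]$. Now \eqref{crit} gives $\tau(\mu_*)>s_1$. Since $\cD$ is open, this contradicts the definition of $\mu_*$.

\medskip
\textbf{Step 3. The set $\cD$ is a rectangle.}
Let $T_k$ be the supremum of $s_k$ over $\cD$. By Steps 1 and 2, $N_k(\Psi)$ is a function of $s_k$ alone. It is bounded on $(0,s]$ for each $s<T_k$, because these values are attained along a compact piece of a single solution. Thus \eqref{crit} yields
\[
 \tau(\mu)=\min\{T_1,T_2/\mu\},
\]
which is \eqref{lifespan}.

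Suppose that $T_1<T_2/\mu$. Then $N_2(v^\mu)$ is bounded up to the blowup time $T_1$, and so is $\|v^\mu_y\|$. By Proposition~\ref{prop:cont}, $\|v^\mu_x\|$ is unbounded. Lemma~\ref{lem:conc} shows that $\delta_\lambda v^\mu$ collapses on a line. The case $T_1>T_2/\mu$ is symmetric.

\medskip
\textbf{Step 4. The exceptional set is meagre.}
By Step 3, all data that blow up without collapsing on a line belong to $\mathcal B:=\{u_0:T_1=T_2<\infty\}$. According to \eqref{lifespan},
\[
 T_1=\sup_\lambda T(\delta_\lambda u_0),\qquad T_2=\sup_\lambda\lambda^2T(\delta_\lambda u_0).
\]
Both are lower semicontinuous in $u_0$, so $\mathcal B$ is a Borel set. The map $\delta_\lambda$ preserves $T_1$ and multiplies $T_2$ by $\lambda^{-2}$. Hence $\mathcal B\cap\delta_\lambda\mathcal B=\emptyset$ for $\lambda\neq1$.

If $\mathcal B$ were not meagre, it would be comeagre in a nonempty open set $O\subseteq\cS$. For $\lambda\neq1$ close to $1$ the open set $O\cap\delta_\lambda O$ is nonempty. The disjoint sets $\mathcal B$ and $\delta_\lambda\mathcal B$ would both be comeagre in it, which contradicts Baire's theorem.

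\medskip
\textbf{Step 5. An open set of line collapse.}
By Lemma~\ref{lem:U}, $E_1(U(2R,2R))<0$. We can therefore choose a nonempty open set $O\subseteq\cS$ on which $E_1\leq-c<0$ and $\|u_0\|_{H^2}+\|zu_0\|$ is bounded. For $u_0\in O$ and small $\lambda$ we have
\[
 E(\delta_\lambda u_0)=E_1(u_0)+\lambda^2E_2(u_0)\leq-c/2 .
\]
The quantity $\int z\cdot j$ is invariant under $\delta_\lambda$. By Lemma~\ref{lem:virial}, the solution with data $\delta_\lambda u_0$ satisfies
\[
 0\leq\int|z|^2\rho(t)\leq C\lambda^{-2}+Ct-2ct^2 .
\]
Hence $T(\delta_\lambda u_0)\lesssim\lambda^{-1}$. On the other hand, $T_2\geq T(u_0)\gtrsim1$ on $O$ by Proposition~\ref{prop:local}. For a sufficiently small fixed $\lambda$ we conclude that $T_1<\lambda^{-2}T_2$ on $O$. All data in the open set $\delta_\lambda O$ thus lead to line collapse.
\end{proof}

\subsection{Minimal mass: Proof of Theorem~\ref{thm:minimal}}

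\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
The solution of \eqref{nls} with data $f_0$ is a pseudoconformal transform of a soliton and blows up at time $1/(4b)$. By Theorem~\ref{thm:sep}, the stated data lead to finite-time blowup.

Conversely, let $u$ have mass $M_*$ and lifespan $T<\infty$. By Proposition~\ref{prop:cont} and symmetry, we may assume that $\|u_x\|$ is unbounded. Lemma~\ref{lem:conc} shows that the whole mass of $r_1(t_n)$ concentrates at one point $x_0$. We translate this point to the origin.

\medskip
\textbf{Step 1. Reduction to zero partial energy.}
By Lemma~\ref{lem:square} and (Q1), $E_1$ is nonnegative on functions of mass $M_*$. Let $\theta(x):=x^2/(1+\epsilon x^2)$, so that $(\theta')^2\leq4\theta$. For all real $s$ we have
\[
 0\leq E_1(e^{is\theta}u)=E_1(u)+2s\int\theta'j_1+s^2\int(\theta')^2\rho .
\]
Consequently,
\[
 \Big|\frac{d}{dt}\int\theta\rho\Big|=2\Big|\int\theta'j_1\Big|\leq4\Big(E_1\int\theta\rho\Big)^{1/2}.
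\]
Since $\int\theta\rho(t_n)\to0$, integration gives $\int\theta\rho(t)\leq4E_1(T-t)^2$. Letting $\epsilon\to0$, we see that $\int x^2\rho(t)\to0$ as $t\to T$. By Lemma~\ref{lem:virial},
\[
 0=\int x^2\rho(0)+4T\int xj_1(0)+4T^2E_1(u_0)=4T^2E_1(v),\qquad v:=e^{ix^2/(4T)}u_0 .
\]

\medskip
\textbf{Step 2. The function $v$ is separated.}
By Lemma~\ref{lem:square} and (Q1), $\phi:=\|v\|_{L^2_y}$ has the form $\kappa^{1/2}R(\kappa(x-x_1))$, and $v_x+2vI_y|v|^2=(\phi'/\phi)v$. Hence $\psi:=v/\phi$ has norm one in $L^2_y$ and solves
\begin{equation}\label{ode}
 \psi_x=-2\phi^2\,\psi\,I_y|\psi|^2 .
\end{equation}
This is an ordinary differential equation in $L^2_y$ with a locally Lipschitz right-hand side. By Lemma~\ref{lem:U}, $U(\phi,g)/\phi$ also solves \eqref{ode}, for every $g\in\cS(\RR)$ of mass $M_*$. Since $\alpha(x_1)=0$, its value at $x=x_1$ is
\[
 \frac{g}{\sqrt{2k}\,\cosh\beta},\qquad k:=\tanh(M_*/2).
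\]
We match this value with $\psi_1:=\psi(x_1,\cdot)$ by defining
\[
 \beta:=\operatorname{artanh}\big(2k\,I_y|\psi_1|^2\big),\qquad g_0:=\sqrt{2k}\,\psi_1\cosh\beta .
\]
Then $g_0\in\cS(\RR)$, $\beta'=|g_0|^2$ and $\beta(\pm\infty)=\pm M_*/2$. Thus $g_0$ has mass $M_*$ and $\beta=I_y|g_0|^2$, as required. Uniqueness for \eqref{ode} gives $v=U(\phi,g_0)$, that is, $u_0=U(e^{-ix^2/(4T)}\phi,g_0)$.
\end{proof}

\subsection{General coefficients: Proof of Theorem~\ref{thm:general}}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We define $M_c:=\inf\{\|u\|^2:u\in\cS,\ E(u)<0\}$.

\medskip
\textbf{Step 1. Bounds for $M_c$.}
By \eqref{tri},
\[
 \Big|\int\rho K\rho\Big|\lesssim\|u\|\|\nabla u\|\|u\|_*^2\lesssim\|u\|^2\cQ(u),
\]
so $M_c>0$. For $s>1$, the function $u=U(sR,sR)$ has mass $s^2M_*$ and $E_1(u)<0$. By \eqref{Esplit}, the energy of $\lambda^{1/2}u(\lambda x,y)$ is $\lambda^2E_1(u)+O(\lambda)$ as $\lambda\to\infty$. It is eventually negative, whatever the values of $a$ and $\chi$. Hence $M_c\leq M_*$.

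If $a=0$ and $\chi\geq0$, then $E\geq E_1+E_2$. This sum is nonnegative for mass at most $M_*$ by Lemma~\ref{lem:square} and (Q1). So $M_c=M_*$ in this case.

\medskip
\textbf{Step 2. Blowup.}
Negative energy is preserved under multiplication by a constant larger than one. It therefore occurs at every mass $M>M_c$. Since $\int q\rho\geq0$, Lemma~\ref{lem:virial} shows that a solution with negative energy has finite lifespan.

\medskip
\textbf{Step 3. Global existence and decay.}
Let $0<\|u\|^2=M<M_c$. Then $E(su)\geq0$ for $s^2<M_c/M$, which implies
\[
 E(u)\geq(1-M/M_c)\,\cQ(u).
\]
By Proposition~\ref{prop:cont}, every solution of mass $M$ is global. This applies in particular to the solution $v$ with data $e^{-iq/4}u_0$. Since $K$ commutes with dilations, \eqref{ds} is pseudoconformally invariant, and uniqueness gives
\[
 u(t,z)=\frac{1}{1+t}\exp\Big(\frac{iq(z)}{4(1+t)}\Big)\,v\Big(\frac{t}{1+t},\frac{z}{1+t}\Big).
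\]
As $v$ is bounded on $[0,1]\times\RR^2$, we conclude that $\|u(t)\|_{L^\infty}\lesssim(1+t)^{-1}$.
\end{proof}

\end{document}
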